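\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathsf C}
\newcommand{\PP}{\mathsf P}
\newcommand{\T}{\mathcal T}
\newcommand{\Z}{\mathcal Z}
\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Anisotropic elasticity and anisotropic plates]
{Generic global uniqueness in inverse boundary value problems for anisotropic elasticity and anisotropic plates in two dimensions}
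\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the determination of a smooth, fully anisotropic elasticity tensor in a plane domain from static measurements on an arbitrarily short arc of the boundary. We prove that every tensor in a residual subset of $C^\infty$ is determined among all tensors of class $C^{21}$ with the same derivatives on the arc. No smallness, material symmetry or analyticity is assumed. The same holds for Kirchhoff--Love plates. The main new tool is a Carleman estimate with a weight that violates the usual subharmonicity condition. It holds after an arbitrarily small rough perturbation of the tensor.
\end{abstract}

\maketitle

\section{Introduction and main results}

This article concerns the recovery of all six elastic moduli of an inhomogeneous plane body, and of all six bending moduli of a thin plate, from static measurements on a part of the boundary.

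Let $\Omega\subset\R^2$ be a bounded connected open set with smooth boundary, and let $\Gamma$ be a nonempty open subset of $\partial\Omega$. By $\T$ we denote the six dimensional cone of positive definite symmetric operators on real symmetric $2\times2$ matrices. A tensor $\C\in\T$ acts on a general matrix through its symmetric part. The set $C^\infty(\ol\Omega;\T)$ is a Baire space. A subset is called {\it residual} if it contains a countable intersection of dense open sets.

We first formulate the problem for the elasticity system. Let $u_f$ solve
$$
\dv(\C(x)\nabla u_f)=0\quad\mbox{in }\Omega,\qquad u_f|_{\partial\Omega}=f .
$$
The local Dirichlet-to-Neumann map is defined by
\begin{equation}\label{DN}
\langle\Lambda_\C f,g\rangle=\int_\Omega \C\nabla u_f:\nabla u_g\,dx
\end{equation}
for $f,g\in H^{1/2}(\partial\Omega)$ supported in $\Gamma$. The inverse problem is:

{\it Does $\Lambda_\C$ determine the tensor $\C$ in $\Omega$?}

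Our main result says that it does for a generic tensor.

\begin{theorem}\label{T1}
There is a residual set $\mathcal G\subset C^\infty(\ol\Omega;\T)$, independent of $\Gamma$, with the following property. Let $\C\in\mathcal G$ and $\wt\C\in C^{21}(\ol\Omega;\T)$, and let $\partial^\beta\C=\partial^\beta\wt\C$ on $\Gamma$ for $|\beta|\le21$. If $\Lambda_\C=\Lambda_{\wt\C}$, then $\C=\wt\C$ in $\Omega$.
\end{theorem}

Only $\C$ is assumed to be generic. The two tensors need not be close to each other or to a constant, and the conclusion involves no gauge. For interior measurements no a priori relation between the tensors is needed. Let $G_\C$ be the solution operator of $-\dv(\C\nabla u)=f$, $u\in H^1_0(\Omega)$.

\begin{corollary}\label{C1}
Let $\C\in\mathcal G$ and $\wt\C\in C^{21}(\ol\Omega;\T)$, and let $\omega\subset\Omega$ be open and nonempty. If $G_\C f=G_{\wt\C}f$ in $\omega$ for all $f\in C_0^\infty(\omega)$, then $\C=\wt\C$ in $\Omega$.
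\end{corollary}

Our second problem concerns a plate with bending tensor $\PP$. For $f\in H^2(\Omega)$ vanishing near $\partial\Omega\setminus\Gamma$, let $v_f$ solve
$$
\dv\dv(\PP(x)v_f'')=0\quad\mbox{in }\Omega,\qquad v_f-f\in H_0^2(\Omega),
$$
where $v''$ is the Hessian matrix. We set $\langle\Pi_\PP f,g\rangle=\int_\Omega\PP v_f'':v_g''\,dx$.

\begin{theorem}\label{T2}
There is a residual set $\mathcal G'\subset C^\infty(\ol\Omega;\T)$, independent of $\Gamma$, with the following property. Let $\PP\in\mathcal G'$ and $\wt\PP\in C^{21}(\ol\Omega;\T)$, and let $\partial^\beta\PP=\partial^\beta\wt\PP$ on $\Gamma$ for $|\beta|\le21$. If $\Pi_\PP=\Pi_{\wt\PP}$, then $\PP=\wt\PP$ in $\Omega$.
\end{theorem}

The sets $\mathcal G$ and $\mathcal G'$ come from the Baire theorem and are not explicit. We have not removed the hypothesis on the derivatives on $\Gamma$, and we do not treat three dimensions. Earlier results are as follows.

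{\bf Isotropic case.}

Imanuvilov and Yamamoto \cite{IY} proved global uniqueness for the two Lam\'e coefficients in the plane, with data on the whole boundary. Their paper is the starting point of this one. Previously, uniqueness was known near constant coefficients \cite{NU}. In three dimensions, uniqueness for a nearly constant shear modulus is proved in \cite{ER}. That restriction was recently removed by OpenAI \cite{O1} and by Diao and Durdiev \cite{DD1}. The proofs of global uniqueness start from a reduction to a system whose principal part is the Laplacian. A general anisotropic tensor admits no such reduction.

{\bf Anisotropic case.}

Ikehata \cite{Ik1,Ik2} studied the problem for plates linearized at a constant tensor, where the answer depends on the multiplicity of the characteristic roots. For the relation between plates and plane elasticity, see \cite{Ik3,KMW}. In three dimensions, C\^arstea, Honda and Nakamura \cite{CHN} treated piecewise constant tensors. Diao and Durdiev \cite{DD2} treated tensors near a constant whose difference has H\"older norm bounded by a fixed multiple of its maximum. We know of no published global uniqueness theorem for the static problem with smooth, fully anisotropic tensors, in any dimension.

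These problems descend from Calder\'on's problem for the conductivity equation \cite{C}; see \cite{SU,N} for the isotropic case. The smooth anisotropic Calder\'on problem in dimensions at least three was recently solved in \cite{O2}, and the proof was simplified and extended in \cite{CFKU}. Our argument has the same outline as those two papers. One glues two Green functions into a mixed kernel, continues it towards the diagonal, and estimates moments on shrinking tubes. The function (\ref{radius}) used below for the radius also appears there.

The new difficulty is that a plane anisotropic tensor defines two conformal structures rather than one. This creates two obstacles.

First, the continuation stops at a cone on which the first structure of one medium corresponds to the second structure of the other. To pass this cone we need a Carleman weight which is not subharmonic for one of the structures. We obtain such an estimate after a rough perturbation which couples the two structures. This is related in spirit to the lifting of small singular values by Hager and Sj\"ostrand \cite{HS,Sj}.

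Second, near the diagonal one needs tubes which are round for both structures. There are none in the real domain, but they exist after complexifying one variable. This requires one of the tensors to be analytic.

Thus we prove a local uniqueness theorem for tensors which are rough in one region and analytic in another. They form a dense set, and the size of the region of uniqueness is uniform. The Baire theorem then removes both assumptions.

There are seven sections. In Section 2 we introduce a first-order system and its mixed kernel, and prove a local continuation result. Section 3 contains the Carleman estimate. In Section 4 we continue the kernel to the complement of a thin cone. In Section 5 we derive equations for the difference of the coefficients and prove local uniqueness. Theorem \ref{T1} and Corollary \ref{C1} are proved in Section 6, and Theorem \ref{T2} in Section 7.

\section{Preliminary results}

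\noindent{\bf Notations.} We write $B(q,r)$ for an open disc, $B_r=B(0,r)$ and $B_r^-=B_r\cap\{x_2<0\}$. The standard basis of $\R^2$ is $e_1,e_2$. The matrix with columns $a,b$ is $(a|b)$, and $J(a_1,a_2)=(a_2,-a_1)$. For a symmetric matrix $\sigma$ we set $\cof\sigma=(\tr\sigma)I-\sigma$. The pairing $\langle\cdot,\cdot\rangle$ is complex bilinear, and $t$ as a superscript denotes the transpose. Finally, $\|v\|_\Psi=\|e^\Psi v\|_{L^2}$.

We use the Stroh formalism \cite{Ti}. For $\C\in\T$ and $u,\psi,u',\psi'\in\mathbb C^2$, the relation
\begin{equation}\label{stroh}
(-\psi'|\psi)=\C(u|u')
\end{equation}
has a unique solution $(u',\psi')=N(u,\psi)$. The real $4\times4$ matrix $N$ depends analytically on $\C$ and determines $\C$. We set
$$
D=\partial_2-N(x)\partial_1 .
$$
In a disc, $\dv(\C\nabla u)=0$ holds if and only if $D(u,\psi)=0$ for some $\psi$. Objects associated with $\wt\C$ carry a tilde.

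The quartic polynomial
\begin{equation}\label{quartic}
p\mapsto\C^{-1}(b\otimes b):(b\otimes b),\qquad b=(-p,1),
\end{equation}
has no real roots. We call $\C$ {\it simple} if its roots are distinct. They are then labeled $p_1,p_2,p_3=\ol p_1,p_4=\ol p_2$, with $\im p_1,\im p_2>0$. Let $b_j=(-p_j,1)$. Since $p_j$ is a root, $\C^{-1}(b_j\otimes b_j)=\sym(a_j\otimes(1,p_j))$ for some $a_j$. Hence $(a_j,b_j)$ is an eigenvector of $N$ with eigenvalue $p_j$. By the symmetry of $\C$, the corresponding left eigenvector is $(b_j,a_j)$. We set $X_j=\partial_2-p_j\partial_1$.

For a real function $w$ we define $\C_w$ by
$$
\C_w^{-1}=\C^{-1}+w\cof .
$$
For constant $w$ this is the shift of Cherkaev, Lurie and Milton \cite{CLM}.

\begin{proposition}\label{alg}
{\bf A)} The vector $\mathbf e=(e_2,0)$ satisfies $N\mathbf e=(-e_1,0)$ for every $\C$. If $\C$ is simple, then $\mathbf e$ is a cyclic vector of $N$.

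{\bf B)} Let $\C$ be smooth and simple, and let $D_w$ be the operator associated with $\C_w$. Locally, $-D_w^t$ is conjugate by a matrix function to
\begin{equation}\label{Zw}
(\Z_wv)_i=X_iv_i+\sum_jQ_{ij}v_j+\sum_jb_{ij}(X_jw)v_j .
\end{equation}
Here $Q_{ij}$ and $b_{ij}$ are smooth and independent of $w$. The value $b_{ij}(x)$ is a continuous function of $\C(x)$, and $b_{ij}\ne0$ for $i\ne j$.
\end{proposition}

{\bf Proof.} The matrix $(e_2|-e_1)$ is antisymmetric, and $(b_j,a_j)\cdot\mathbf e=1$ for every $j$. This proves A).

If $(-\psi'|\psi)$ is symmetric, its cofactor is $(J\psi|J\psi')$. So the matrix associated with $\C_w$ is $GNG^{-1}$, where $G=I+w\mathbf B$ and $\mathbf B(u,\psi)=(J\psi,0)$. Since $\mathbf B^2=0$,
$$
G^{-1}D_wG=D+(\partial_2w-N\partial_1w)\mathbf B .
$$
In the eigenbasis of $N$, the $(j,i)$ entry of the last term is a nonzero multiple of $(X_jw)\,b_j\cdot Jb_i=(X_jw)(p_i-p_j)$. Transposition gives B). $\blacksquare$

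Let $z_j$ be a local isothermal coordinate, $X_jz_j=0$. For $\im p>0$ we set
$$
\sigma(p)=\frac1{\im p}\begin{pmatrix}|p|^2&-\re p\\-\re p&1\end{pmatrix}.
$$
Let $\sigma_j=\sigma_{j+2}=\sigma(p_j)$ for $j=1,2$, and $\Delta_j=\dv\sigma_j\nabla$. Then $\Delta_j$ is a positive multiple of the Laplacian in the coordinate $z_j$. If $\Delta_j\varphi>0$ on the closure of a small disc $\omega$, the Carleman estimate for $\ol\partial$ reads
\begin{equation}\label{carl}
\tau^{1/2}\|v\|_{\tau\varphi}\le C\|X_jv\|_{\tau\varphi},\qquad v\in H^1_0(\omega),\quad\tau>0 .
\end{equation}
If $\Delta_1\varphi$ and $\Delta_2\varphi$ are both positive, the same estimate holds for large $\tau$ for any system $\operatorname{diag}(X_j)+Q$ with bounded $Q$. In particular, solutions of such systems have the unique continuation property from open sets \cite{Ca}.

We call two commuting operators $\Z=\operatorname{diag}(Z_a)+Q$ and $\Z'=\operatorname{diag}(Z'_a)+Q'$ on an open subset of $\R^4$ a {\it Cauchy--Riemann pair} if, for each $a$, the vector fields $Z_a,Z_a'$ commute and span the $(0,1)$ vectors of a complex structure. All coefficients and holomorphic coordinates below are at least of class $C^{10}$. We set
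$$
\DD U=(\Z U,\Z'U),\qquad\DD(F_1,F_2)=\Z F_2-\Z'F_1 .
$$
Then $\DD^2=0$, and the system $\DD U=F$ is overdetermined elliptic.

\begin{proposition}\label{horm}
Let $P$ be a sufficiently small ball with a given center. Let $\Psi\in C(\ol P)$ be plurisubharmonic for all the complex structures of a Cauchy--Riemann pair. If $F=(F_1,F_2)\in L^2(P)$ and $\DD F=0$, then $\DD U=F$ has a solution with $\|U\|_{-\Psi}\le\|F\|_{-\Psi}$. The size of $P$ does not depend on $\Psi$.
\end{proposition}

{\bf Proof.} We use H\"ormander's theorem \cite[Theorem 2.2.3]{H}. On a pseudoconvex domain of diameter $\varrho$, every $\ol\partial$-closed $(0,q)$-form $f\in L^2$, $q\ge1$, equals $\ol\partial u$ with $\|u\|_{-\Psi}\le C\varrho\|f\|_{-\Psi}$, where $C$ is independent of the plurisubharmonic weight $\Psi$.

A small ball $P$, of radius $\varrho$, is pseudoconvex for each structure. The principal part $\DD_0$ of $\DD$ is a direct sum of $\ol\partial$-complexes. Let all norms be $\|\cdot\|_{-\Psi}$. Since $\DD F=0$, we have $\|\DD_0F\|\le C\|F\|$. We solve $\DD_0G=\DD_0F$ and then $\DD_0U=F-G$, with $\|G\|+\|U\|\le C\varrho\|F\|$. The remainder $F-\DD U=G-(\DD-\DD_0)U$ is $\DD$-closed and has norm at most $C\varrho\|F\|$. We iterate and sum. $\blacksquare$

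Let $\C,\wt\C$ be defined on $\ol B_R$. We call them {\it indistinguishable} if $\C=\wt\C$ in $B_R^-$ and there are bounded operators $E,\wt E:L^2(B_R)\to H^1(B_R)$ such that
\begin{equation}\label{indist}
\begin{gathered}
DE=\wt D\wt E=I\ \mbox{ on }L^2(B_R),\qquad ED=\wt E\wt D=I\ \mbox{ on }H_0^1(B_R),\\
Ef=\wt Ef\ \mbox{ in }B_R^-\quad\mbox{for }f\in L^2(B_R^-).
\end{gathered}
\end{equation}
Suppose that both tensors are simple and of class $C^{20}$, and write $Ef(y)=\int E(x,y)f(x)dx$. For $x\ne y$ we define the {\it mixed kernel}
$$
K(x,y)=E(x,y)\ \mbox{ if }y_2<0,\qquad K(x,y)=\wt E(x,y)\ \mbox{ if }x_2<0 .
$$
The two definitions agree on the overlap, and
\begin{equation}\label{mixed}
\partial_{x_2}K-\partial_{x_1}(KN(x))=0,\qquad\partial_{y_2}K-\wt N(y)\partial_{y_1}K=0 .
\end{equation}
In the eigenbases, (\ref{mixed}) is $\DD K=0$ for a Cauchy--Riemann pair in which $\Z$ acts in $x$ and $\Z'$ acts in $y$. It has sixteen structures, indexed by $(j,k)$, with holomorphic coordinates $z_j(x),\wt z_k(y)$. By ellipticity, $K$ and all $L^2$ solutions of (\ref{mixed}) are of class $C^3$. Unique continuation in each variable gives unique continuation on connected open subsets of $\R^4$.

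\begin{proposition}\label{ext}
Let $\Theta$ be smooth and real near $o=(x^0,y^0)$, with $\Theta(o)=0$ and $d\Theta(o)\ne0$. A solution $K$ of (\ref{mixed}) in $\{\Theta>0\}$ extends as a solution to a neighborhood of $o$ in each of the following cases.

{\bf A)} The set $\{\Theta<0\}$ is strictly pseudoconvex at $o$ for all sixteen structures.

{\bf B)} There is a smooth function $\Psi=\varphi(x)+\wt\varphi(y)$ such that
\begin{equation}\label{touch}
\Psi(o)=0,\qquad d\Psi(o)=d\Theta(o),\qquad\Psi''(o)<\Theta''(o)\ \mbox{ on }\ker d\Theta(o),
\end{equation}
and there are discs $\omega\ni x^0$, $\omega'\ni y^0$ and a number $A$ such that, for all large $\tau$,
$$
\|v\|_{\tau\varphi}\le\tau^A\|\Z v\|_{\tau\varphi}\ \mbox{ on }H_0^1(\omega),\qquad
\|v\|_{\tau\wt\varphi}\le\tau^A\|\Z'v\|_{\tau\wt\varphi}\ \mbox{ on }H_0^1(\omega').
$$
\end{proposition}

{\bf Proof.} In case A) let $\Psi=\Theta+M\Theta^2-\gamma|\cdot-o|^2$ with $M$ large and $\gamma>0$ small. It satisfies (\ref{touch}) and is strictly plurisubharmonic near $o$ for all the structures. We claim that in both cases there are a small neighborhood $P$ of $o$ and a number $A$ such that, for all large $\tau$,
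\begin{align}
\|V\|_{\tau\Psi}&\le\tau^A\|\DD V\|_{\tau\Psi},&&V\in H_0^1(P),\label{E0}\\
\inf_{V\in H_0^1(P)}\|f-\DD V\|_{\tau\Psi}&\le\tau^A\|\DD f\|_{\tau\Psi},&&f=(f_1,f_2)\in C_0^1(P).\label{E1}
\end{align}

In case A) let $P$ be a ball. Then (\ref{E0}) follows from (\ref{carl}) on the slices $y=\mbox{const}$. If $F=(F_1,F_2)$ annihilates $\DD H_0^1(P)$, then $\Z^tF_1+\Z'^tF_2=0$. Proposition \ref{horm} for the transposed pair gives $U$ with $\Z^tU=F_2$, $\Z'^tU=-F_1$ and $\|U\|_{-\tau\Psi}\le\|F\|_{-\tau\Psi}$. Hence $\langle f,F\rangle=\langle\DD f,U\rangle$, and (\ref{E1}) follows by duality.

In case B) let $P=\omega\times\omega'$. Then (\ref{E0}) is clear. Let $\pi$ be the projection onto $\Z H_0^1(\omega)$ which is orthogonal for $\|\cdot\|_{\tau\varphi}$, and let $L=\Z^{-1}\pi$. Both commute with $\Z'$. For $V=Lf_1$ we have
$$
f_2-\Z'V=L\DD f,\qquad\Z'(f_1-\Z V)=-(I-\pi)\DD f .
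$$
The two assumed estimates now give (\ref{E1}), with a larger $A$.

By (\ref{touch}) we may assume that $\Psi<0$ on $\{\Theta\le0\}\cap\ol P$ except at $o$. Let $\theta\in C_0^\infty(P)$ equal one near $o$. There is $c>0$ such that $\Psi\le-c$ on $\supp\nabla\theta\cap\{\Theta\le2\epsilon\}$ for all small $\epsilon$. Let $\chi$ be smooth, zero for $\Theta\le\epsilon$ and one for $\Theta\ge2\epsilon$. Then $f=\theta\DD(\chi K)$ is supported in $\{\Theta\le2\epsilon\}$, and $\DD f$ in $\{\Psi\le-c\}$. By (\ref{E1}) and then (\ref{E0}), there are $V_\tau\in H_0^1(P)$ with
$$
\|f-\DD V_\tau\|_{\tau\Psi}\le C\tau^Ae^{-c\tau},\qquad\|V_{\tau+1}-V_\tau\|_{\tau\Psi}\le C\tau^{2A}e^{-c\tau}.
$$
So, along the integers, $V_\tau$ converges in $L^2(\{\Psi>-c/2\})$ to a solution of $\DD V=f$. Let $\mu$ be the supremum of $\Psi$ on $P\cap\{\Theta\le2\epsilon\}$. By (\ref{E0}), $\|V_\tau\|_{\tau\Psi}\le C\tau^{2A}e^{\mu\tau}$, so $V=0$ on $\{\Psi>\mu\}$.

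Fix a neighborhood $P'\subset\{\theta=1,\ \Psi>-c/2\}$ of $o$ with $P'\cap\{\Theta>0\}$ connected. Since $\mu\to0$ as $\epsilon\to0$, for small $\epsilon$ the solution $\chi K-V$ of (\ref{mixed}) in $P'$ equals $K$ on a nonempty open set. By unique continuation it extends $K$. $\blacksquare$

\section{Construction of rough perturbations and a Carleman estimate}

Let $\beta\ge0$ be a smooth radial function supported in $\{1/4<|\xi|<4\}$, with $\sum_{n\in\mathbb Z}\beta(4^{-n}\xi)=1$ for $\xi\ne0$. Let $\NN_0\subset\NN_1\subset\cdots$ be subsets of $\R^2$ such that $\NN_n$ is $c2^{-n}$-separated for some $c>0$. For an integer $m\ge30$ we set
\begin{equation}\label{W}
W(x)=\sum_{n\ge0}\sum_{b\in\NN_n}w_n(x-b),\qquad\widehat w_n(\xi)=|\xi|^{-m-2}\beta(4^{-n}\xi).
\end{equation}
Since $w_n(x)=4^{-nm}w_0(4^nx)$, the function $W$ is real and has bounded continuous derivatives up to order $m-1$.

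\begin{proposition}\label{rough}
Let $\C^0$ be a constant simple tensor, with matrices $\sigma_1,\sigma_2$. Let $\alpha\in\R^2$ and a real symmetric matrix $S$ satisfy
\begin{equation}\label{aS}
\sigma_1\alpha\cdot\sigma_2\alpha\ne0,\qquad\tr(\sigma_1S)=0<\tr(\sigma_2S).
\end{equation}
There are $L_1$ and $m_0$ such that for every $L_2$ there is $\gamma>0$ with the following property. Let $\C$ and $\varphi$ be smooth near $x^0$, let $\kappa>0$, and suppose that at $x^0$
\begin{equation}\label{near}
|\C-\C^0|+\kappa^{-1}|\nabla\C|+|\nabla\varphi-\alpha|+|\kappa^{-1}\varphi''-S|<\gamma .
\end{equation}
Suppose that, in a fixed neighborhood of $x^0$ and for large $n$, the set $\NN_n$ is $L_1\kappa^{-1/2}2^{-n}$-separated and $L_2\kappa^{-1/2}2^{-n}$-dense. Let $m\ge m_0$, and let $w=\varepsilon W$ near $x^0$ with $\varepsilon\ne0$. Then there are a disc $\omega\ni x^0$ and a number $A$ such that, for all large $\tau$,
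\begin{equation}\label{RC}
\|v\|_{\tau\varphi}\le\tau^A\|\Z_wv\|_{\tau\varphi},\qquad v\in H_0^1(\omega).
\end{equation}
The indices $1$ and $2$ may be interchanged.
\end{proposition}

Note that (\ref{near}) allows $\Delta_1\varphi<0$.

{\bf Proof.} By $c_0,C_0$ we denote positive constants depending only on $\C^0,\alpha,S$. Other constants may depend on everything except $\tau$. Take small concentric discs $\omega\Subset\omega'$ about $x^0$. On $\ol{\omega'}$ we have
$$
\Delta_2\varphi\ge c_0\kappa,\qquad|\Delta_1\varphi|\le C_0\gamma\kappa .
$$
Write $P=e^{\tau\varphi}\Z_we^{-\tau\varphi}=P_0+V$, where $V_{ij}=b_{ij}X_jw\in C^{m-2}$. Then $P_0=\operatorname{diag}(P_j)+Q$ with $P_j=X_j-\tau X_j\varphi$. The symbol of $P_j$ vanishes only at the frequency $\tau\xi_j(x)$, where
$$
\xi_1=-\xi_3=J\sigma_1\nabla\varphi,\qquad\xi_2=-\xi_4=J\sigma_2\nabla\varphi .
$$
These four vectors are distinct, because $i\xi_j-\nabla\varphi$ is a nonzero multiple of $(1,p_j)$. By (\ref{aS}), the numbers $|\xi_2-\xi_1|$ and $|\xi_2+\xi_1|$ differ by at least $c_0$.

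Suppose that (\ref{RC}) fails for every $A$. Then the infimum of $\|Pv\|_{L^2}/\|v\|_{L^2}$ over $H_0^1(\omega)$ is $O(\tau^{-\infty})$ along a sequence $\tau\to\infty$. A minimizer is a Dirichlet eigenfunction of $P^*P$, so $\|v\|_{H^3(\omega)}\le\tau^C\|v\|_{L^2}$. We extend it by zero and normalize it. Interpolation gives Lipschitz functions $v$, supported in $\ol\omega$, with
\begin{equation}\label{quasi}
\max_j\|v_j\|_{L^\infty}=1,\qquad\|Pv\|_{L^\infty}=O(\tau^{-\infty}).
\end{equation}
We pass to subsequences freely.

{\it Step 1: the frequencies of $v$.} Let $\chi\in C_0^\infty(\R^2)$ equal one near $\pm\xi_1(\ol{\omega'})$ and vanish near $\pm\xi_2(\ol{\omega'})$. Let $v^\flat$ have Fourier transform $\chi(\xi/\tau)\widehat v(\xi)$. We claim that
\begin{equation}\label{flat}
\|v-v^\flat\|_{L^2}=O(\tau^{2-m}).
\end{equation}
Let $\Pi,\Pi'$ be Fourier multipliers $1-\chi(\xi/\tau)$ for two such functions $\chi$, with the symbol of $\Pi'$ equal to one near the support of the symbol of $\Pi$. We use the semiclassical calculus \cite{Zw}, and the following $L^2$ estimates hold modulo $O(\tau^{-\infty})$. The function $\Pi v$ is negligible outside any neighborhood of $\ol\omega$. By (\ref{carl}) for $j=2,4$ and by ellipticity for $j=1,3$,
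$$
\tau^{1/2}\|\Pi v_j\|\le C\|P_j\Pi v_j\|\le C\|\Pi'v\|+C\|\Pi(Q+V)v\| .
$$
We split $Q+V$ at the frequency $c\tau$, with $c$ small. The low part contributes at most $C\|\Pi'v\|$, and the high part is $O(\tau^{2-m})$ in $L^\infty$. Hence $\|\Pi v\|\le C\tau^{-1/2}\|\Pi'v\|+C\tau^{2-m}$. Iterating with $2m$ nested cutoffs gives (\ref{flat}).

Let $b$ be a sequence of points converging in $\omega'$. By (\ref{quasi}) and interior estimates, $v(b+z/\tau)$ converges locally uniformly in $z$. The $j$th component of the limit, multiplied by $e^{-i\xi_j\cdot z}$, is a bounded entire function of $z_1+p_jz_2$, hence a constant. By (\ref{flat}), the bounded sequence $v^\flat(b+z/\tau)$ has the same limit, so the constants with $j=2,4$ vanish. Thus $v_2,v_4\to0$ uniformly, and
\begin{equation}\label{blow}
v_j^\flat(b+z/\tau)=v_j(b)e^{i\xi_j(b)\cdot z}+o(1)
\end{equation}
locally uniformly in $z$.

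{\it Step 2: $v$ is large at a point of the net.} By Step 1, $|v_k(x^\tau)|=1$ for some $x^\tau\in\omega$ and some $k\in\{1,3\}$. The numbers $\beta(4^{-n}\tau(\xi_2\pm\xi_1))$ vanish unless $\tau/C_0\le4^n\le C_0\tau$. Let $n_-\le n\le n_+$ be this range. Choose $a\in\NN_{n_-}$ with $|a-x^\tau|\le C_0L_2(\kappa\tau)^{-1/2}$.

For a point $b$, let $\Phi_{j,b}$ be the quadratic polynomial in $z_j$ such that $\Phi_{j,b}(b)=\varphi(b)$ and
$$
\varphi-\re\Phi_{j,b}=(\partial_{z_j}\partial_{\ol z_j}\varphi)(b)\,|z_j-z_j(b)|^2+O(|x-b|^3).
$$
Consider $f=v_k\exp(\tau(\Phi_{k,x^\tau}-\varphi))$ in the disc $B(x^\tau,(\gamma\kappa\tau)^{-1/2})$. There $|f|\le C_0$ and $X_kf=O(1)$. So $f$ differs by $o(1)$ from a holomorphic function of $z_k$, and the Cauchy estimate gives
$$
|f(a)-f(x^\tau)|\le C_0L_2\gamma^{1/2}+o(1).
$$
Also $\tau|\varphi-\re\Phi_{k,x^\tau}|(a)\le C_0L_2^2\gamma+o(1)$. If $\gamma$ is small in terms of $L_2$, we conclude that
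\begin{equation}\label{large}
|v_k(a)|\ge1/2 .
\end{equation}

{\it Step 3: a test function.} Choose $l\in\{2,4\}$ with $|\xi_l-\xi_k|<|\xi_l+\xi_k|$. We construct a Gaussian beam
$$
g=\theta e^{\tau(\Phi_{l,a}-\varphi)}\sum_{\nu=0}^4\tau^{-\nu}g^\nu,
$$
where $\theta$ is a cutoff to a small fixed neighborhood of $\lim a$. Replace the lower-order coefficient of $\Z_w^t$ by its Taylor polynomial of degree eight at $a$. Since $X_j\Phi_{l,a}\ne0$ for $j\ne l$, the transport equations determine $g^\nu_j$, $j\ne l$, from $g^{\nu-1}$, with $g_j^0=0$. The component $g_l^\nu$ solves a scalar equation with principal part $X_l$. We obtain amplitudes bounded in $C^\infty$, with $g^0_l(a)=1$, such that
$$
|g|\le2e^{-c_0\kappa\tau|x-a|^2},\qquad\|P^tg\|_{L^2}=O(\tau^{-4}).
$$
Up to errors which are $O(\tau^{-\infty})$ in the Schwartz class, the frequencies of $g$ and of $P_0^tg$ lie in an arbitrarily small neighborhood of $-\xi_l(a)$, dilated by $\tau$. In particular $\langle v^\flat,P_0^tg\rangle=O(\tau^{-\infty})$. We have
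$$
\langle Pv,g\rangle=\langle v-v^\flat,P^tg\rangle+\langle v^\flat,P_0^tg\rangle+\langle Vv^\flat,g\rangle .
$$
Hence (\ref{quasi}) and (\ref{flat}) yield
\begin{equation}\label{small}
\langle Vv^\flat,g\rangle=O(\tau^{-m-2}).
\end{equation}

{\it Step 4: evaluation of (\ref{small}).} We insert (\ref{W}). The products $b_{ij}v_j^\flat g_i$ have frequencies of size comparable to $\tau$, up to negligible errors. So only boundedly many $n$, with $4^n$ comparable to $\tau$, contribute. The term with index $(n,b)$ is at most $C\tau^{-m-1}(1+\tau^{1/2}|b-a|)^{-3}$, and these bounds are uniformly summable. We may therefore pass to the limit term by term, substituting $x=b+z/\tau$ and using (\ref{blow}). Dividing (\ref{small}) by $\varepsilon\tau^{-m-1}$, we obtain
\begin{equation}\label{sum}
\sum_{j=1,3}\mu_j\sum_{n=n_-}^{n_+}\beta\bigl(4^{-n}\tau(\xi_l-\xi_j)\bigr)\sum_{b\in\NN_n}g_l(b)v_j(b)=o(1).
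\end{equation}
Here all coefficients are evaluated at $\lim a$, and
$$
\mu_j=i\,b_{lj}\,\frac{(-p_j,1)\cdot(\xi_l-\xi_j)}{|\xi_l-\xi_j|^{m+2}}\ne0 .
$$
By the choice of $l$, the other coefficient is at most $|\mu_k|/10$ in modulus if $m_0$ is large. For each $j$ the factors $\beta$ are nonnegative and add up to one. Each $\NN_n$ in (\ref{sum}) contains $a$ and is $c_0L_1(\kappa\tau)^{-1/2}$-separated in $\omega'$. Hence $\sum_{b\ne a}|g_l(b)|\le1/10$ if $L_1$ is large. Both choices depend only on $\C^0,\alpha,S$. By (\ref{large}), the left-hand side of (\ref{sum}) has modulus at least
$$
|\mu_k|\Bigl(\frac12-\frac1{10}-\frac{11}{100}\Bigr)-o(1).
$$
This is a contradiction. $\blacksquare$

\section{Continuation of the mixed kernel}

Fix a smooth function $\chi_0(x_2)$ which is zero for $x_2\le4$ and one for $x_2\ge5$.

\begin{proposition}\label{tube}
Let $\C^0$ be a constant simple tensor and let $r_0>0$. There are $R>10$, $\delta>0$, $m_0$ and sets $\NN_n$ with the following property. Let $\C$ be smooth, let $\wt\C\in C^{20}$, and let $w=\varepsilon\chi_0W$ with $\varepsilon\ne0$ and $m\ge m_0$. Suppose that $\C$, $\C_w$ and $\wt\C$ are within $\delta$ of $\C^0$ in $C^1(\ol B_R)$, and that $\C_w$ and $\wt\C$ are indistinguishable. Then their mixed kernel extends as a solution of (\ref{mixed}) to
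\begin{equation}\label{tubeset}
\{(x,y):\ |x|<2,\ |y|<2,\ |x-y|>r_0\}.
\end{equation}
\end{proposition}

{\bf Proof.} We choose $R$ after all the barriers below, and $\delta$ last. Strict pseudoconvexity is an open condition on the $2$-jet of the defining function and the $1$-jet of the structure. So it suffices to verify it for the constant structures of $\C^0$, on compact sets of jets.

{\it Step 1: the domain of continuation.} We use the coordinates
$$
s=x_1+y_1,\qquad t=x_2+y_2,\qquad d=x-y
$$
in the region $|s|,|t|,|d|<R/2$, $d\ne0$. The kernel is given on $\{t<|d_2|\}$. Consider the open subsets of this region which contain $\{t<|d_2|\}$, are stable under decreasing $t$, and carry an extension of $K$. By unique continuation the extensions agree. The union of these sets is $\{t<t_*(s,d)\}$, where $t_*\ge|d_2|$ is lower semicontinuous.

We say that a smooth function $b(s,d)$ has a {\it contact} if $t_*-b$ has a local minimum at a point where $t_*<R/2$. Then $K$ is defined on $\{\Theta>0\}$ near the corresponding point $o$, where $\Theta=b-t+\mbox{const}$ vanishes at $o$. By the maximality of $t_*$, Proposition \ref{ext} cannot apply at a contact.

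{\it Step 2: the corner.} We claim that, for some $c>0$ depending only on $\C^0$,
\begin{equation}\label{corner}
t_*(s,d)\ge c|d|\qquad\mbox{for }|s|,|d|\le R/10 .
\end{equation}
By dilation it suffices to consider a point $(s^*,d^*)$ with $|d^*|=1$. Let $M$ be large. We may assume that $|d_2^*|<1/(4M)$. Consider
$$
b=\frac1{8M}+Md_2^2-(s-s^*)^2-(d_1-d_1^*)^2
$$
on the set where $|d_2|\le1/(4M)$ and $(s-s^*)^2+(d_1-d_1^*)^2\le1/(8M)$. On the boundary of this set, $b\le|d_2|\le t_*$.

Up to $O(M^{-1/2})$, the differential of $b-t$ is that of $\lambda d_2-t$ for some $|\lambda|\le1/2$. The function $d_2$ cannot vanish identically on a complex line in $\{\lambda d_2=t\}$, because the plane $\{x_2=y_2=0\}$ is totally real for every structure. So all the Levi forms are at least $cM-C>0$, and there is no contact. Hence $t_*\ge b$, which proves (\ref{corner}).

{\it Step 3: the critical cone.} For the constant structures, $z_j(x)=x_1+p_jx_2$. The plane $\{z_1(x)=z_2(y)\}$ has the form $\{d=td^0\}$, and $\{z_2(x)=z_1(y)\}$ is $\{d=-td^0\}$. Here $d^0\ne0$ because $p_1\ne p_2$, and $|d_2^0|<1$ because $\im p_1,\im p_2>0$.

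Let $\|\cdot\|$ be a norm given by an inner product, with $\|d^0\|=1$. Its gradient $\mathbf n$ at $d^0$ can be any vector with $\mathbf n\cdot d^0=1$. The vectors $\alpha_\pm=\pm\mathbf n-e_2$ then run over lines which miss the origin. The quadratic form $\sigma_1\alpha\cdot\sigma_2\alpha$ has positive trace. We can therefore fix the norm so that this form does not vanish at $\alpha_\pm$.

Consider $\Theta_\lambda=\lambda\|d\|-t$ at a point with $d=\mathbf w$, where
\begin{equation}\label{param}
\lambda>0,\qquad\|\mathbf w\|=1,\qquad|\mathbf w_2|\le\lambda .
\end{equation}
Its Hessian is nonnegative. The null space of the Hessian within $\ker d\Theta_\lambda$ is the plane $\ell=\{d=t\mathbf w/\lambda\}$. So the Levi form for the structure $(j,k)$ is positive unless $\ell$ is a complex line. Since $\ell$ contains the vector $x=y=e_1$, this would mean $\ell=\{z_j(x)=z_k(y)\}$. The case $j=k$ is impossible because $\mathbf w\ne0$. The case $\im p_j\im p_k<0$ is impossible because it gives $|d_2|>|t|$. Thus all sixteen Levi forms are positive, except at the two {\it critical values} $(\mathbf w,\lambda)=(\pm d^0,1)$.

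{\it Step 4: crossing the critical cone.} Fix a critical value. Then $\nabla_x\Theta_1=\alpha_\pm$ and $\ell=\{z_j(x)=z_k(y)\}=\{y=Fx\}$, with $\{j,k\}=\{1,2\}$. On $\ell$ we have
$$
y_1+py_2=x_1+(ap+b)x_2\qquad\mbox{for all }p,
$$
with real $b$ and $a>0$. Hence $F^{-1}\sigma(p)F^{-t}$ is a positive multiple of $\sigma(ap+b)$. The map $p\mapsto ap+b$ takes $p_k$ to $p_j$, and $p_j$ to $p_*=p_j+a(p_j-p_k)$. So $p_j$ lies strictly between $p_k$ and $p_*$ on a straight line.

The number $\tr(\sigma(p)S)$ has the sign of $S_{11}|p|^2-2S_{12}\re p+S_{22}$. We choose this function to be $\pm\re(p-p_j)$ if $\re p_j\ne\re p_k$, and $\pm(|p-\re p_j|^2-(\im p_j)^2)$ otherwise. With the appropriate sign,
$$
\tr(\sigma(p_*)S)<0=\tr(\sigma_jS)<\tr(\sigma_kS).
$$

Fix $\lambda_*\in(|d_2^0|,1)$ and set $c_1=(\lambda_*-|d_2^0|)/8$. Let $L_1$, $m_0$ and $\gamma$ be given by Proposition \ref{rough}, for both critical values, with $L_2=6L_1c_1^{-1/2}$. Set $\gamma'=\gamma/10$ and
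$$
S_1=S-2\gamma'I,\qquad S_2=F^{-t}(\gamma'I-S)F^{-1}.
$$
Then $\tr(\sigma_1S_2)>0$ and $\tr(\sigma_2S_2)>0$. The form $S_1\oplus S_2$ is negative definite on $\ell$. Hence, for a small $\kappa_0>0$ and for both critical values,
\begin{equation}\label{below}
\kappa_0(S_1\oplus S_2)<\Theta_1''\quad\mbox{on }\ker d\Theta_1 .
\end{equation}

We define $\NN_n$ inductively as increasing maximal $2L_1(c_1\kappa_0)^{-1/2}2^{-n}$-separated subsets of $\{x_2\ge5\}$ for the Riemannian metric $|dx|^2/x_2$. Let $r\le R$ and $\kappa=\kappa_0/r$. The hypothesis of Proposition \ref{rough} on the sets $\NN_n$ then holds at every point $x$ with
\begin{equation}\label{where}
5<c_1r\le x_2\le2r .
\end{equation}

Suppose that (\ref{where}) holds at $o=(x,y)$. Suppose also that the gradient of $\Theta$ at $o$, and $r\Theta''(o)$, are sufficiently close to the gradient and the Hessian of $\Theta_1$ at a critical value. Take quadratic polynomials $\varphi,\wt\varphi$ with Hessians $\kappa S_1,\kappa S_2$, whose sum agrees with $\Theta$ to first order at $o$. Then (\ref{below}) gives (\ref{touch}). If $\delta R$ is small, Proposition \ref{rough} gives the Carleman estimate in $x$, and (\ref{carl}) gives the one in $y$. By Proposition \ref{ext} B), there is no contact at $o$.

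{\it Step 5: the barriers.} By (\ref{corner}) there is $\lambda_0\in(0,\lambda_*)$ such that $t_*\ge2\lambda_0\|d\|$ for $|s|,|d|\le R/10$. Let $\lambda_1>\lambda_0$, $0<r_1<r_2$ and $\epsilon>0$ be given. Since $\int^\infty dr/r=\infty$, there are $R_1>r_2$ and a smooth concave function $f$ on $[r_1,R_1]$ such that
$$
f(r)=\lambda_1(r-r_1)\ \mbox{ on }[r_1,r_2],\qquad f'\ge\lambda_0,\qquad r|f''|\le\epsilon,\qquad f(R_1)\le2\lambda_0R_1 .
$$
We have $f(r)\le r(f'(r)+\epsilon)$, because $(f-rf')'\le\epsilon$. Consider
$$
b=f(\|d\|)-f(R_1)s^2/R_2^2\qquad\mbox{for }r_1\le\|d\|\le R_1,\quad|s|\le R_2 ,
$$
with $R_2$ large. On the boundary of this set, $b\le t_*$, provided that $R$ is large.

If $t_*\ge b$ fails, there is a contact at which $|d_2|\le t<f(r)$, where $r=\|d\|$. Set $\mathbf w=d/r$ and $\lambda=f'(r)\in[\lambda_0,\lambda_1]$. Then $|\mathbf w_2|\le\lambda+\epsilon$. If $R_2$ is large, $\nabla\Theta$ and $r\Theta''$ differ by $O(\epsilon)$ from the gradient and the Hessian of $\Theta_\lambda$ at $\mathbf w$. By Step 3 and compactness, $(\mathbf w,\lambda)$ lies in any prescribed neighborhood of the critical values, if $\epsilon$ is small.

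We use this twice. First take $\lambda_1=\lambda_*<1$ and $r_1=1$. The critical values are then out of reach, so $t_*\ge b$. Since $r_2$ and $R_2$ can be arbitrarily large,
\begin{equation}\label{first}
t_*\ge\lambda_*\|d\|-2
\end{equation}
holds on any prescribed bounded set, provided that $R$ is large and $\delta$ is small.

Next choose $r_1$ so that $|d|>r_0$ implies $\|d\|>2r_1$. Let $\lambda_1=\max(2,10/r_1)$, and take $r_2\ge6/c_1$ so large that $|d|\le4$ implies $\|d\|\le r_2$. We arrange that (\ref{first}) holds on the whole domain of this second barrier. At a contact, $\lambda$ is close to one, so $r\ge r_2$. Also $\mathbf w$ is close to $\pm d^0$, so $|d_2|\le(\lambda_*-4c_1)r$. By (\ref{first}),
$$
x_2=\frac{t+d_2}2\ge2c_1r-1\ge c_1r\ge6,\qquad x_2\le t\le2r .
$$
This is (\ref{where}), and Step 4 excludes the contact. Thus $t_*\ge b$. For large $R_2$ this gives $t_*\ge9$ when $r_0<|d|<4$ and $|s|<4$, which covers (\ref{tubeset}). $\blacksquare$

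From now on $N$ is the matrix associated with the first of the two indistinguishable tensors. Let $\mathcal U$ be the component of the interior of $\{N=\wt N\}\cap B_{3/2}$ which contains $B^-_{3/2}$.

\begin{proposition}\label{cone}
For every sufficiently small $\epsilon_1>0$ there are $r_0,\delta>0$, depending only on $\epsilon_1$ and $\C^0$, with the following property. Let two indistinguishable tensors of class $C^{20}$ be within $\delta$ of $\C^0$ in $C^1(\ol B_2)$, and let their mixed kernel extend to (\ref{tubeset}). Let $B=B(q,1/10)\subset\mathcal U$ with $|q|\le1$. Then, for $y$ in a neighborhood of $\ol B$, the kernel extends to
\begin{equation}\label{coneset}
\epsilon_1\dist(y,B)<|x-y|<1/4,
\end{equation}
and $K(x,y)=E(x,y)$ for $y\in B$.
\end{proposition}

{\bf Proof.} Let $r_0\le\epsilon_1/10$. As in Step 1 above, there is a least upper semicontinuous function $0\le r_*\le r_0$ on $B_{3/2}$ such that $K$ extends to $\{r_*(y)<|x-y|<1/4\}$. For $y\in\mathcal U$ the kernel of $E$ also solves (\ref{mixed}). By unique continuation, $K=E$ and $r_*=0$ there.

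Let $a\in(1/20,1/10)$. Suppose that $r_*(y)-\epsilon_1(|y-q|-a)$ has a positive maximum on the annulus $a\le|y-q|\le a+r_0/\epsilon_1$. It is attained at an interior point $y^0$. Near $y^0$ the kernel is defined where $\Theta=|d|-\epsilon_1|y-q|+\mbox{const}$ is positive.

Dilate by the factor $1/r_*(y^0)$. Up to $O(r_0)$, the $2$-jet of $\Theta$ becomes that of $|d|-\epsilon_1\nu\cdot y$ at $d=\mathbf w$, with unit vectors $\nu,\mathbf w$. As in Step 3, the Levi form of this function for the constant structure $(j,k)$ is positive unless $\{x=y+\epsilon_1(\nu\cdot y)\mathbf w\}$ is a complex line. That would mean
$$
z_j(y)+\epsilon_1z_j(\mathbf w)\,\nu\cdot y=c\,z_k(y)\qquad\mbox{for all }y .
$$
For $j\ne k$ this is impossible because $\epsilon_1$ is small. For $j=k$ it is impossible because $z_j$ is not a multiple of a real linear function.

So, if $r_0$ and $\delta$ are small, Proposition \ref{ext} A) applies at every point of the circle $|x-y^0|=r_*(y^0)$. This contradicts the minimality of $r_*$. We conclude by letting $a\to1/10$. $\blacksquare$

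\section{Equations for the difference of the coefficients and local uniqueness}

\begin{proposition}\label{local}
There is $\epsilon_1>0$, depending only on $\C^0$, with the following property. Let $\C,\wt\C\in C^{20}$ be indistinguishable, with values sufficiently close to $\C^0$, and let $\C=\wt\C$ in a disc $B$. Suppose that the conclusion of Proposition \ref{cone} holds, and that $\C$ is real analytic near a point of $\partial B$. Then $\C=\wt\C$ near that point.
\end{proposition}

{\bf Proof.} We move the point to the origin and set $h=\wt N-N$.

{\it Step 1: the moments.} Let $y$ be near $0$, and let $D\eta=0$ in a disc about $y$ of radius larger than $\epsilon_1\dist(y,B)$. We set
$$
T_y\eta=\int K(x,y)D(\theta\eta)(x)\,dx ,
$$
where $\theta$ is a cutoff equal to one near $\{|x-y|\le\epsilon_1\dist(y,B)\}$. By (\ref{mixed}), this is independent of $\theta$, and $\wt D_y(T_y\eta)=0$ for fixed $\eta$. For $y\in B$, (\ref{indist}) gives $T_y\eta=\eta(y)$.

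Extend $N(z,y_2)$ holomorphically in $z$. Let $F$ be bounded and holomorphic in a small disc $|z-y_1|<r$. The Cauchy--Kovalevskaya theorem gives a solution of
$$
D\eta_F=0\ \mbox{ in }B(y,r/C_1),\qquad\eta_F(x_1,y_2)=F(x_1),
$$
with $|\eta_F|\le2\sup|F|$. The constant $C_1$ depends only on a bound for $|N|$, hence only on $\C^0$. We define
$$
A_yF=T_y\eta_F-F(y_1).
$$
This is a continuous functional on functions holomorphic near the disc $|z-y_1|\le C_1\epsilon_1\dist(y,B)$. It vanishes for $y\in B$. On matrices it acts column by column.

If $F(y,z)$ is of class $C^1$ and holomorphic in $z$, then
\begin{equation}\label{AF}
\wt D(A_yF)=A_y[\partial_{y_2}F-N(z,y_2)\partial_zF]-\wt N(y)A_y[\partial_{y_1}F]+h(y)\partial_zF(y,y_1).
\end{equation}
Indeed, for $F=\eta(z,y_2)$ with $D\eta=0$, both sides equal $h\partial_1\eta$. At a point $y^0$ where $F(y^0,\cdot)=0$, the formula is the Leibniz rule. Near any given $y^0$, every $F$ is a sum of two such functions.

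Let $k_n(y)=A_y[(z-y_1)^nI]$ and $N_l=\partial_1^lN/l!$. By (\ref{AF}), $\wt Dk_0=0$. Since $k_0=0$ in $B$, unique continuation gives $k_0=0$. For $n=1,2$, formula (\ref{AF}) now reads
\begin{align}
h&=\wt Dk_1+\sum_{l\ge1}k_lN_l,\label{k1}\\
\wt Nk_1-k_1N&=\frac12\wt Dk_2+\sum_{l\ge1}k_{l+1}N_l .\label{k2}
\end{align}
By Proposition \ref{alg} A), $h\mathbf e=0$ and $N_l\mathbf e=0$ for $l\ge1$. So (\ref{k1}) gives $\wt D(k_1\mathbf e)=0$, and hence $k_1\mathbf e=0$.

Since $\mathbf e$ is cyclic and $\wt N(0)=N(0)$, the map $k\mapsto(\wt Nk-kN,k\mathbf e)$ is injective for $y$ near $0$. We can therefore solve (\ref{k2}) for $k_1$ and substitute in (\ref{k1}). This gives
\begin{equation}\label{heq}
h=\mathcal P_2k_2+\mathcal P_1\Bigl(\sum_{n\ge2}k_nN_{n-1}\Bigr)+\sum_{n\ge2}k_nN_n ,
\end{equation}
where $\mathcal P_i$ is a differential operator of order $i$ with $C^{18}$ coefficients.

{\it Step 2: the tubes.} Let $\epsilon>0$ be small, depending only on $\C^0$ as specified in Step 3, and let $\epsilon_1\le\epsilon/(16C_1)$. Let $\rho_0$ be the signed distance to $\partial B$, positive outside, plus $|y|^2$. Set $\rho=\rho_0-M\rho_0^2$, where $M$ is chosen large in Step 3. Let $\nu=\nabla\rho(0)$.

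Since $h''(0)=0$, for small $\varrho<\epsilon/4$ we have in $B_{20\varrho}$
$$
\tfrac12\le\partial_\nu\rho\le|\nabla\rho|\le2,\qquad\wt\Delta_k\rho\le-cM,\qquad|h''|\le\epsilon^2/200 .
$$
Also $\dist(y,B)+|y|^2\le2\rho$ in $B_{20\varrho}\setminus B$. Let $P$ be the ball of radius $\varrho$ about the origin in the variables $(y,z)\in\R^2\times\mathbb C$. Fix $t_0>0$ so small that
$$
Y=\{y\in B_{20\varrho}\setminus B:\ \rho\le3t_0\}\subset B_{\varrho/10}.
$$
For large $\tau$ and $0<t\le t_0$, consider the hypothesis
\begin{equation}\label{hyp}
|h|\le\tau^{-9/4}e^{2\tau(\rho-t)}\qquad\mbox{on }B_{20\varrho}\cap\{\rho\le t\}.
\end{equation}
We assume it in Steps 2--4. All constants below are independent of $\tau$ and $t$. We set
\begin{equation}\label{radius}
r(s)=\frac\epsilon\tau\log\bigl(1+e^{\tau(s-t)}\bigr).
\end{equation}
Then $0<r'\le\epsilon$, the function $\log r$ is concave, and $r'\ge r$ wherever $r\le\epsilon/2$. We claim that
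\begin{equation}\label{hr}
|h|\le r(\rho)^2\ \mbox{ in }B_{2\varrho},\qquad|\nabla h|\le10\,r(\rho)\ \mbox{ in }\ol B_\varrho .
\end{equation}
For $\rho\le t$ the first bound follows from $r(\rho)\ge\epsilon e^{\tau(\rho-t)}/(2\tau)$. For $\rho(y)>t$ let $s=2(\rho(y)-t)$. The points $y-s\nu$ and $y-2s\nu$ lie in $\{\rho\le t\}$. Estimating the second difference gives
$$
|h(y)|\le3\tau^{-9/4}+\frac{\epsilon^2}{50}(\rho-t)^2\le\frac{\epsilon^2}{16}\bigl(\tau^{-1}+\rho-t\bigr)^2\le r(\rho)^2 .
$$
The second bound follows by Taylor's formula on the disc $B(y,r(\rho(y)))$.

{\it Step 3: pseudoconvexity.} On matrix functions $U(y,z)$ consider $\Z'=\partial_{\ol z}$ and
$$
\Z U=\partial_{y_2}U-\partial_{y_1}(U\wt N(y))-N(z,y_2)\partial_zU .
$$
In the eigenbases of $N(z,y_2)$ and $\wt N(y)$ this is a Cauchy--Riemann pair. Its holomorphic coordinates are $z_j(z,y_2)$ and $\zeta=\wt z_k(y)$. We take $\varrho$ so small that Proposition \ref{horm} applies in $P$.

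Let $d=z-y_1$ and $\phi=r^{-1}(|d|)-\rho(y)$, where $r^{-1}$ is the inverse function. We claim that the level sets of $\phi$ are strictly pseudoconvex on $\ol P\cap\{\phi\ge0\}$, for every $(j,k)$.

The complex curves transversal to the fibers $y=\mbox{const}$ are the graphs $d(\zeta)$ with
$$
\partial_{\ol\zeta}d=a(\zeta,d):=\frac{\wt p_k(y)-p_j(y_1+d,y_2)}{\wt X_k\ol\zeta}.
$$
The function $a$ is holomorphic in $d$. The level set $\phi=s$ has the defining function $\log|d|-\log r(\rho+s)$. Put $g=(r'/r)(\rho+s)$, so that $1\le g\le\epsilon/|d|$ and $g'\le0$. A complex curve is tangent to the level set when
$$
\frac{\partial_\zeta d}d=2g\,\partial_\zeta\rho-\frac{\ol a}{\ol d}.
$$
Along the curve, $\partial_\zeta\partial_{\ol\zeta}\log|d|=\re\partial_\zeta(a/d)$. Hence the Levi form equals
\begin{equation}\label{levi}
\frac{|a|^2}{|d|^2}+\re\Bigl[\frac{a_\zeta}d-\frac{a_d\,\ol a}{\ol d}+2g\Bigl(a_d-\frac ad\Bigr)\partial_\zeta\rho\Bigr]-g\,\partial_\zeta\partial_{\ol\zeta}\rho-g'|\partial_\zeta\rho|^2 .
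\end{equation}

Let $j\ne k$. Then $|a|$ is bounded below. We choose $\epsilon$, in terms of the roots of $\C^0$ only, so that $4\epsilon|\partial_\zeta\rho|\le|a|$. Then (\ref{levi}) is at least $|a|^2/(2|d|^2)-C/|d|$, which is positive for small $\varrho$.

Let $j=k$. By (\ref{hr}), $|a|+|a_\zeta|\le C(|h|+|\nabla h|+|d|)\le C|d|$. So (\ref{levi}) is at least $cMg-C(1+g)$, with $c$ and $C$ independent of $M$. This is positive for large $M$, and the claim is proved.

Consequently, for a large $\lambda$ depending on $\tau$ and $t$, the function $\Psi=\max(e^{\lambda\phi}-1,0)$ is plurisubharmonic in $P$ for all the structures. It vanishes exactly on the tube $P_r=P\cap\{|z-y_1|\le r(\rho(y))\}$.

{\it Step 4: estimate of the moments.} Let $F=(z-y_1)^nf(y)$, where $f\ne0$ is a smooth matrix function with compact support in $Y'=B_{\varrho/2}\cap\{\rho<2t_0\}$. We apply Proposition \ref{horm} with a large multiple of $\Psi$ as the weight. By dominated convergence we obtain a function $U\in C^1(P)$, holomorphic in $z$, such that
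\begin{equation}\label{Ubound}
\Z U=F,\qquad\|U\|_{L^2(P_r)}\le2\|F\|_{L^2(P_r)}\le4\|r(\rho)^{n+1}f\|_{L^2}.
\end{equation}
Taking the trace in (\ref{AF}) gives
$$
\partial_2\tr(A_yU)-\partial_1\tr(A_y[U\wt N])=\tr(k_nf)+\tr(h\,\partial_zU(y,y_1)).
$$
All terms vanish in $B$. We multiply by a fixed cutoff $\theta(\rho)$, equal to one for $\rho\le2t_0$ and to zero for $\rho\ge3t_0$, and integrate by parts.

Let $u(y)$ be the $L^2$ norm of $U(y,\cdot)$ on the disc $|z-y_1|\le r(\rho)$. By (\ref{hr}) and the Cauchy estimate, $|h\,\partial_zU(y,y_1)|\le Cu(y)$ on $Y$. On the compact set $Y\cap\{\rho\ge2t_0\}$ we have
$$
r(\rho)\ge\epsilon\rho/2,\qquad C_1\epsilon_1\dist(y,B)\le\epsilon\rho/8 .
$$
So $|A_yU|\le Cu(y)$ there. It follows that $|\int\tr(k_nf)\,dy|\le C\|U\|_{L^2(P_r)}$. By (\ref{Ubound}) and duality,
\begin{equation}\label{kn}
\|r(\rho)^{-n-1}k_n\|_{L^2(Y')}\le C\qquad\mbox{uniformly in }n .
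\end{equation}

We have $|N_l|\le C^{l+1}$, and $r(\rho)\le\varrho$ is small. So (\ref{kn}) shows that $k_2$ and the two sums in (\ref{heq}), divided by $r(\rho)^3$, are bounded in $L^2(Y')$.

Let $y\in Y$ with $\rho(y)\le t$, and set $\ell=\tau^{-1}e^{\tau(\rho(y)-t)/6}$. On $B(y,\ell)$ we have $r(\rho)\le C\tau^{-1}e^{\tau(\rho(y)-t)}$. We test (\ref{heq}) against a mollifier at scale $\ell$ which reproduces polynomials of degree at most $14$. This yields
\begin{equation}\label{gain}
|h(y)|\le C\ell^{-3}\sup_{B(y,\ell)}r(\rho)^3+C\ell^{15}\le Ce^{\frac52\tau(\rho(y)-t)}.
\end{equation}

{\it Step 5: iteration.} Let $\tau'=5\tau/4$ and $t'=t-\tau^{-1}\log\tau$. The right-hand side of (\ref{gain}) equals $C\tau^{-5/2}e^{2\tau'(\rho-t')}$. So, for large $\tau$, (\ref{hyp}) for $(\tau,t)$ implies (\ref{hyp}) for $(\tau',t')$.

Since $h\in C^{20}$ vanishes in $B$, we have $|h|\le C\max(\rho,0)^{20}$. Hence (\ref{hyp}) holds for every large $\tau$ with $t=7\tau^{-1}\log\tau$. We start from one such pair and iterate. The total decrease of $t$ is at most $6\tau^{-1}\log\tau$, while the first parameter tends to infinity. Therefore $h=0$ on $\{\rho<\tau^{-1}\log\tau\}$, which is a neighborhood of the origin. $\blacksquare$

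\section{Completion of the proof of Theorem \ref{T1}}

For each constant simple tensor $\C^0$, fix $\epsilon_1$, $r_0$, $R$ and $\delta$, in this order, so that Propositions \ref{local}, \ref{cone} and \ref{tube} apply. We call a tensor $\C$ on $\ol B_R$ {\it rigid} if it has the following property: every $\wt\C\in C^{20}(\ol B_R)$ which is within $\delta$ of $\C^0$ in $C^1$, and is indistinguishable from $\C$, equals $\C$ in $B_1$.

\begin{proposition}\label{dense}
Let $\C$ be a polynomial tensor with $\|\C-\C^0\|_{C^1(\ol B_R)}<\delta$. Let $m\ge m_0$ and $w=\varepsilon\chi_0W$. Then $\C_w$ is rigid for all small $\varepsilon\ne0$.
\end{proposition}

{\bf Proof.} By Proposition \ref{tube}, the mixed kernel extends to (\ref{tubeset}). In $B_4$ the tensor $\C_w=\C$ is analytic. The set of $q\in\ol B_1$ with $B(q,1/10)\subset\mathcal U$ is nonempty and closed. By Propositions \ref{cone} and \ref{local} it is also open in $\ol B_1$. Hence $B_1\subset\mathcal U$. $\blacksquare$

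Fix a disc $\Omega_0\supset\ol\Omega$. Choose countably many $\C^0$ so that the balls $|\C-\C^0|<\delta/4$ cover all simple tensors. Choose also a countable dense set of orientation preserving similarities of $\R^2$. By a {\it chart} we mean one of these tensors together with one of these similarities which maps $\ol B_R$ into $\Omega_0$. In a chart, tensors are transformed by the rotation and regarded as functions on $\ol B_R$.

\begin{proposition}\label{generic}
The tensors $\C\in C^\infty(\ol\Omega_0;\T)$ with the following two properties form a residual set.

{\bf A)} The set $\Sigma$ of points at which $\C$ is not simple is discrete in $\Omega_0$.

{\bf B)} In every chart, if $\C$ and $\wt\C\in C^{21}(\ol B_R)$ are within $\delta/2$ of $\C^0$ in $C^1(\ol B_R)$ and are indistinguishable, then $\C=\wt\C$ in $B_1$.
\end{proposition}

{\bf Proof.} The quartic (\ref{quartic}) is a surjective linear function of $\C^{-1}$, with values in a five dimensional space. It has a multiple root exactly when it is the square of a definite quadratic polynomial. So the tensors which are not simple form a closed submanifold of $\T$ of codimension two. Property A) is therefore generic by Thom's transversality theorem.

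Fix a chart and an integer $M$. Let $\mathcal F_M$ be the set of $\C\in C^1(\ol B_R)$ for which there is $\wt\C$ such that:
\begin{itemize}
\item $\|\C-\C^0\|_{C^1}\le\delta/2$ and $\|\wt\C-\C^0\|_{C^1}\le\delta/2$;
\item $\|\wt\C\|_{C^{20,1}}\le M$ and $\sup_{B_1}|\C-\wt\C|\ge1/M$;
\item $\C$ and $\wt\C$ are indistinguishable, with $\|E\|,\|\wt E\|\le M$.
\end{itemize}
This set is closed in $C^1$. Indeed, along a subsequence the tensors $\wt\C$ converge in $C^{20}$ and the operators $E,\wt E$ converge weakly, and (\ref{indist}) passes to the limit.

Suppose that the preimage of $\mathcal F_M$ in $C^\infty(\ol\Omega_0;\T)$ has an interior point. Then it contains all the smooth tensors in some open ball of $C^k(\ol\Omega_0)$, for some finite $k\ge1$. Since $\mathcal F_M$ is closed, the whole ball is mapped into $\mathcal F_M$. The ball contains a polynomial tensor. It therefore contains the rigid tensor of Proposition \ref{dense}, if $m>k$ and $\varepsilon$ is small. But no rigid tensor belongs to $\mathcal F_M$.

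So these countably many closed preimages are nowhere dense. Property B) holds outside their union. $\blacksquare$

Let $\mathcal G$ be the set of restrictions to $\ol\Omega$ of the tensors of Proposition \ref{generic}. It is residual. To see this, use a continuous linear extension operator to write $C^\infty(\ol\Omega_0)$ as the product of $C^\infty(\ol\Omega)$ and the kernel of the restriction. By the Kuratowski--Ulam theorem \cite[Theorem 8.41]{Ke}, a meager subset of a product of Polish spaces has meager sections over a residual set. On the other hand, the positive extensions of a given $\C\in C^\infty(\ol\Omega;\T)$ form a nonempty open subset of the fiber.

\begin{proposition}\label{global}
Let $\C$ be as in Proposition \ref{generic}, and let $\Omega'\Subset\Omega_0$ be open and connected. Let $\wt\C\in C^{21}(\Omega')$ be bounded and uniformly positive. Let $G,\wt G:H^{-1}(\Omega')\to H_0^1(\Omega')$ be the solution operators. Suppose that $\C=\wt\C$ in a disc $\omega\subset\Omega'$, and that $Gf=\wt Gf$ in $\omega$ for all $f\in C_0^\infty(\omega)$. Then $\C=\wt\C$ in $\Omega'$.
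\end{proposition}

{\bf Proof.} We may assume that $\omega\cap\Sigma=\emptyset$. Let $\mathcal O$ be the component of the interior of $\{\C=\wt\C\}\setminus\Sigma$ which contains $\omega$. Unique continuation holds in $\mathcal O$. Applying it, then the symmetry of $G$ and $\wt G$, and then unique continuation again, we obtain
\begin{equation}\label{GG}
Gf=\wt Gf\ \mbox{ in }\mathcal O\qquad\mbox{for all }f\in H^{-1}\mbox{ with compact support in }\mathcal O .
\end{equation}

Suppose that $\mathcal O\ne\Omega'\setminus\Sigma$. Since the latter set is connected, some disc $B\subset\mathcal O$ touches $\partial\mathcal O$ at a point $p\in\Omega'\setminus\Sigma$. Rotate so that the outer normal of $B$ at $p$ is $e_2$. Choose $\C^0$ from our countable family within $\delta/4$ of $\C(p)=\wt\C(p)$.

For small $s>0$, the map $x\mapsto p-se_2/2+sx$ takes the closure of $B_{2R}^-$ into $B$ and $\ol B_{2R}$ into $\Omega'$. The image of $B_1$ contains $p$, and both rescaled tensors are within $\delta/3$ of $\C^0$ in $C^1(\ol B_R)$. These properties persist for a nearby chart, in which we now work.

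Fix a disc $B_*\Subset B_{2R}^-\setminus\ol B_R$. For $f=(f^1,f^2)\in L^2(B_R)$, extended by zero, let $u\in H_0^1(\Omega')$ solve
$$
\dv\sigma=\partial_1f^2,\qquad\sigma=\C(\nabla u-f^1\otimes e_2).
$$
There is a unique $\psi\in H^1(B_{2R})$ with mean zero on $B_*$ such that $\partial_1\psi=\sigma e_2$ and $\partial_2\psi=f^2-\sigma e_1$. We set $Ef=(u,\psi)|_{B_R}$, and define $\wt E$ in the same way.

By (\ref{stroh}), the equation $D(u,\psi)=f$ is equivalent to
\begin{equation}\label{inhom}
(f^2-\partial_2\psi|\partial_1\psi)=\C(\nabla u-f^1\otimes e_2).
\end{equation}
So $DE=I$. By uniqueness, $ED\eta=\eta$ for $\eta\in H_0^1(B_R)$. If $f\in L^2(B_R^-)$, then (\ref{GG}) gives $u=\wt u$ in $B_{2R}^-$, and hence $\psi=\wt\psi$ there.

Thus the two tensors are indistinguishable. By Proposition \ref{generic} B) they agree near $p$, which contradicts $p\in\partial\mathcal O$. Hence $\mathcal O=\Omega'\setminus\Sigma$, and $\C=\wt\C$ in $\Omega'$ by continuity. $\blacksquare$

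{\bf Proof of Theorem \ref{T1}.} Extend $\C\in\mathcal G$ to a tensor as in Proposition \ref{generic}. Let $\Omega'$ be the union of $\Omega$ and a small disc centered on $\Gamma$ whose closure meets $\partial\Omega$ only in $\Gamma$. Set $\wt\C=\C$ in $\Omega'\setminus\Omega$. By the hypothesis on the derivatives, $\wt\C\in C^{21}(\Omega')$.

Let $\omega$ be a disc in $\Omega'\setminus\ol\Omega$, and let $u=Gf$ with $f\in C_0^\infty(\omega)$. The trace of $u$ on $\partial\Omega$ is supported in $\Gamma$. Replace $u$ inside $\Omega$ by the solution for $\wt\C$ with the same trace. Since $\Lambda_\C=\Lambda_{\wt\C}$, the resulting function is $\wt Gf$. Hence $Gf=\wt Gf$ in $\omega$, and Proposition \ref{global} applies. $\blacksquare$

{\bf Proof of Corollary \ref{C1}.} Take $f=-\dv(\C\nabla u)$ with $u\in C_0^\infty(\omega)$. Then $G_{\wt\C}f=u$ in $\omega$, so $\dv((\C-\wt\C)\nabla u)=0$. Hence the quadratic form of $\C-\wt\C$ vanishes in $\omega$ on all matrices $\sym(a\otimes\xi)$. These include the open set of symmetric matrices with negative determinant. So $\C=\wt\C$ in $\omega$, and Proposition \ref{global} applies with $\Omega'=\Omega$. $\blacksquare$

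\section{Reduction of the plate equation and proof of Theorem \ref{T2}}

We associate with $\PP$ the tensor $\C=(\cof\circ\,\PP\circ\cof)^{-1}$. This correspondence is a homeomorphism of $C^\infty(\ol\Omega;\T)$ and commutes with rotations. Let $\mathcal G'$ be the preimage of $\mathcal G$.

In a disc, a symmetric matrix field $\mathbf s\in L^2$ has the form $\sym\nabla u$ with $u\in H^1$ if and only if $\dv\dv\cof\mathbf s=0$. Let $\nabla^\perp v=(-\partial_2v,\partial_1v)$. For $\psi=\nabla^\perp v$ we have $(-\partial_2\psi|\partial_1\psi)=\cof v''$. So, in a disc, $v$ solves the plate equation if and only if $D(u,\nabla^\perp v)=0$ for some $u$; compare \cite{Ik3,KMW}. In particular, the plate equation has the unique continuation property where $\C$ is simple.

\begin{proposition}\label{plate}
Proposition \ref{global} remains true when $G$ and $\wt G$ are the solution operators $H^{-2}(\Omega')\to H_0^2(\Omega')$ of the plate equations.
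\end{proposition}

{\bf Proof.} The proof of (\ref{GG}), now with $H^{-2}$, and the choice of the chart are unchanged. It remains to construct $E$.

Let $\vartheta\in C_0^\infty(B_*)$ have integral one. The Bogovski\u{\i} operator \cite[Section III.3]{Ga} is a bounded map $\mathcal B:L^2(B_R)\to H_0^1(B_{2R})$ with $\dv\mathcal Bg=g-\vartheta\int g$. The support of $\mathcal Bg$ lies in the convex hull of $\supp g\cup\supp\vartheta$. For $f=(f^1,f^2)\in L^2(B_R)$ we set
$$
\psi_0=\mathcal B(f^2\cdot e_2),\qquad
\mathbf s_0=\C^{-1}\sym(f^2-\partial_2\psi_0|\partial_1\psi_0)+\sym(f^1\otimes e_2).
$$
The matrix $(f^2-\partial_2\psi_0|\partial_1\psi_0)$ is already symmetric in $B_R$. Let $v\in H_0^2(\Omega')$ solve
$$
\dv\dv(\PP v''+\cof\mathbf s_0)=0 .
$$
Then $\mathbf s_0+\C^{-1}\cof v''=\sym\nabla u$ in $B_{2R}$ for a unique $u$ which is orthogonal to the rigid motions in $L^2(B_*)$. We define $Ef=(u,\psi_0+\nabla^\perp v)|_{B_R}$. By Korn's inequality $E$ is bounded, and (\ref{inhom}) gives $DE=I$.

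Let $f=D(u,\psi)$ with $(u,\psi)\in H_0^1(B_R)$. By (\ref{inhom}), $\dv\psi=f^2\cdot e_2$. Hence $\psi-\psi_0=\nabla^\perp v$ for some $v\in H_0^2(B_{2R})$. This $v$ and the given $u$ satisfy the equations above, so $Ef=(u,\psi)$.

Finally, let $f\in L^2(B_R^-)$. Then $\mathbf s_0$ is supported in the closure of $B_{2R}^-$ and is the same for both tensors. By (\ref{GG}), $v=\wt v$ in $B_{2R}^-$, and hence $u=\wt u$ there. So (\ref{indist}) holds, and the proof ends as before. $\blacksquare$

{\bf Proof of Theorem \ref{T2}.} We extend the domain and the tensors as in the proof of Theorem \ref{T1}. For $f\in C_0^\infty(\omega)$, the solution $Gf$ has the same Dirichlet data on $\partial\Omega$ as a function vanishing near $\partial\Omega\setminus\Gamma$. Replacing it inside $\Omega$ and using $\Pi_\PP=\Pi_{\wt\PP}$, we find that $Gf=\wt Gf$ in $\omega$. Proposition \ref{plate} gives $\C=\wt\C$, that is, $\PP=\wt\PP$. $\blacksquare$

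\end{document}
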